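\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dist}{\mathbf{dist}}
\newcommand{\vis}{\mathbf{vis}}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
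\numberwithin{equation}{section}

\title[Dark Forests in All Dimensions]{Almost Every Tree is Hidden:\\ Dark Forests in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Place a ball of radius $\eps$, a tree, at each point of a set $Y\subseteq\R^d$. Boshernitzan and Solomon proved that a relatively dense forest in the plane has a hidden point, and left higher dimensions open. We show that, for every $d\ge2$ and every $Y$, a ball of radius $T$ contains only $o(T^d)$ points of $Y$ from which some ray avoids the other trees. If $Y$ is uniformly separated, the visible part of the boundaries of the trees in that ball has area $o(T^d)$. In particular, Mitchell's dark forest conjecture holds in every dimension. The proof rests on a recurrence theorem: for a continuous action of $\R^d$ on a compact metric space with an invariant probability measure, almost every point is recurrent in all directions at once, and has only countably many directional limit sets.
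\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $d\ge2$ is an integer, $B(x,r)$ is an open Euclidean ball, and $\sigma$ is the uniform probability measure on the unit sphere $\SS^{d-1}$. A set $Y\subseteq\R^d$ is \emph{$R$-dense} if it meets every ball of radius $R$, and \emph{$\delta$-separated} if distinct points of $Y$ are at least $\delta$ apart. It is \emph{relatively dense}, respectively \emph{uniformly separated}, if this holds for some $R$, respectively some $\delta>0$.

\begin{definition}
For $Y\subseteq\R^d$, $\eps>0$ and $0<L\le\infty$, let $\vis_L(Y;\eps)$ be the set of $x\in\R^d$ for which some $v\in\SS^{d-1}$ satisfies
\[
\dist\big(\{x+tv\mid 0\le t<L\},\,Y\setminus\{x\}\big)\ge\eps .
\]
Points of $\vis(Y;\eps)\df\vis_\infty(Y;\eps)$ are \emph{$\eps$-visible}, and all other points are \emph{$\eps$-hidden}. The balls $B(y,\eps)$, $y\in Y$, are the \emph{trees}.
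\end{definition}

A point inside a tree, other than its center, is hidden for a trivial reason. We therefore look for hidden points among the centers and on the boundaries of the trees.

Mitchell's dark forest conjecture states that a maximal packing of unit disks in a large disk hides some point. It was proved by Dumitrescu and Jiang \cite{DJ}. The main theorem of Boshernitzan and Solomon \cite{BS} extends this to every relatively dense $Y\subseteq\R^2$ and every $\eps>0$; their proof finds hidden points on the boundaries of trees. In \cite[\S7]{BS} they raise the problem of passing to $d>2$. They also ask whether $Y\not\subseteq\vis(Y;\eps)$ for a relatively dense $Y\subseteq\R^2$, assuming that each point is $\eps$-visible from finitely many directions.

Visibility of the centers is related to the \emph{minimal distance problem}. There one asks how many points can be placed in a ball of radius $T$, with a line through each, so that each line is at distance at least $1$ from all the other points. The trivial bound is $O(T^d)$. In the plane the answer is $T^{3/2+o(1)}$, by Cohen, Pohoata and Zakharov \cite{CPZ} and Pohoata \cite{Po}. For $d=3$, Maldague, Wang and Zakharov \cite{MWZ} proved the bound $O(T^{3-\gamma})$ for some $\gamma>0$. For $d\ge4$ we know of no published improvement of the trivial bound.

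Our main result holds in every dimension and assumes no density.

\begin{thm}\label{thm:main}
For all $\eps,\delta,\eta>0$ there is a finite $L=L(d,\eps,\delta,\eta)$ such that the following hold for every $Y\subseteq\R^d$ and every ball $B$ of radius $T\ge L$.
\begin{enumerate}
\item $\#\big(Y\cap B\cap\vis_L(Y;\eps)\big)\le\eta T^d$.
\item If $Y$ is $\delta$-separated, then
\[
\sum_{y\in Y\cap B}\sigma\{u\in\SS^{d-1}\mid y+\eps u\in\vis_L(Y;\eps)\}\le\eta T^d .
\]
\end{enumerate}
\end{thm}

Thus, in a uniformly separated forest of positive lower density, the hidden centers and the hidden boundary area both have asymptotic proportion $1$. The next corollary settles the two problems from \cite{BS} mentioned above, the second without its finiteness assumption. Part (2) is Mitchell's conjecture in $\R^d$.

\begin{cor}\label{cor:dark}
\leavevmode
\begin{enumerate}
\item For all $\eps,R,\eta>0$ there is a finite $L=L(d,\eps,R,\eta)$ such that, if $Y\subseteq\R^d$ is $R$-dense, then every ball of radius $L$ contains a point $y\in Y\setminus\vis_L(Y;\eps)$ for which at most a proportion $\eta$ of $\partial B(y,\eps)$ lies in $\vis_L(Y;\eps)$.
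\item If $T$ is large enough in terms of $d$, then for every maximal packing of unit balls in $B(0,T)$ there is a point, outside their closures, from which every ray meets one of them.
\end{enumerate}
\end{cor}

Theorem \ref{thm:main} follows from a dynamical statement. Let $\R^d$ act continuously on a compact metric space $\Omega$, and write the action as $\omega+x$. The \emph{limit set of $\omega$ in direction $v$} is
\[
\Lambda(\omega,v)\df\bigcap_{s>0}\overline{\{\omega+tv\mid t\ge s\}} .
\]

\begin{thm}\label{thm:rec}
Let $\mu$ be an invariant Borel probability measure on $\Omega$. Then $\mu$-almost every $\omega$ has the following properties.
\begin{enumerate}
\item $\omega\in\Lambda(\omega,v)$ for every $v\in\SS^{d-1}$.
\item The family of sets $\{\Lambda(\omega,v)\mid v\in\SS^{d-1}\}$ is at most countable.
\end{enumerate}
\end{thm}

For one fixed direction, (1) is Poincar\'e's recurrence theorem. Here the direction may depend on $\omega$, as the direction of a ray depends on its tree. This also distinguishes (2) from the theorem of Pugh and Shub \cite{PS} on the exceptional directions of an ergodic action.

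For relatively dense planar sets, the setting of \cite{BS}, we also find the optimal order of growth of the number of visible centers.

\begin{thm}\label{thm:plane}
If $Y\subseteq\R^2$ is $R$-dense and $0<\eps\le R\le T$, then
\[
\#\big(Y\cap B(0,T)\cap\vis_{40T}(Y;\eps)\big)\le CR^2T/\eps^3,
\]
where $C$ is an absolute constant.
\end{thm}

Linear growth in $T$ occurs for $Y=2\eps\Z^2\cup(\eps\Z\times\{0\})$, where the points $((2k+1)\eps,0)$ are $\eps$-visible in the vertical direction.

\begin{remark}
Theorem \ref{thm:main}(1) gives the bound $o(T^d)$ for the minimal distance problem in every dimension. By examples of Hunter, Pohoata, Verstra\"ete and Zhang \cite{HPVZ}, this cannot be replaced by $O(T^{d-\gamma})$ with $\gamma>0$ independent of $d$. Our proof uses compactness, and gives neither a rate nor an explicit value of $L$.
\end{remark}

\subsection*{The structure of the paper}
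Section \ref{sec:plane} contains the short proof of Theorem \ref{thm:plane}. In Section \ref{sec:main} we deduce Theorem \ref{thm:main} and Corollary \ref{cor:dark} from Theorem \ref{thm:rec}. Most of the work is the proof of Theorem \ref{thm:rec} in Section \ref{sec:rec}. Section \ref{sec:open} lists two questions.

\section{Proof of Theorem \ref{thm:plane}}\label{sec:plane}

We use an $L^2$ argument, in the spirit of Roth's method as described in \cite{CPZ}. Rescale so that $\eps=1$. For each point $y$ being counted, fix a direction $v_y$ as in the definition of $\vis_{40T}$. Cover $\partial B(0,20T)$ by a bounded number of disks $B(z,T)$ with $\norm z=20T$. It suffices to fix $z$ and to bound the number $N$ of points $y$ whose ray crosses this circle inside $B(z,T)$.

Tile the plane by squares $Q$ of side $4R$. Choose $y_Q\in Y$ within $R$ of the center of $Q$, and put $D_Q=B(y_Q,1/2)\subseteq Q$. Let
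\[
h_Q=\frac{1_{D_Q}}{|D_Q|}-\frac{1_Q}{|Q|},\qquad h=\sum_{Q\cap B(z,3T)\ne\varnothing}h_Q .
\]
The sum has $O(T^2/R^2)$ terms and is supported in $B(z,9T)$. If $\varphi$ is a test function with mean $\varphi_Q$ on $Q$, the scale invariant Sobolev--Poincar\'e inequality for $H^{1/2}(Q)\subseteq L^4(Q)$ gives
\[
\Big|\int h_Q\varphi\Big|^2\le C\norm{\varphi-\varphi_Q}_{L^4(Q)}^2\le C\iint_{Q\times Q}\frac{|\varphi(x)-\varphi(x')|^2}{\norm{x-x'}^3}\,dx\,dx'.
\]
By Cauchy--Schwarz and duality, $\norm h_{\dot H^{-1/2}}^2\le CT^2/R^2$. The Plancherel formula for the Radon transform turns this into
\begin{equation}\label{eq:radon}
\int\Big|\int_\ell h\Big|^2d\ell\le CT^2/R^2,
\end{equation}
where $d\ell$ is the invariant measure on oriented lines.

For each of the $N$ points $y$, let $\mathcal L_y$ be the set of oriented lines that pass within $1/4$ of $y$ and whose direction $v$ satisfies $\norm{v-v_y}\le1/(200T)$. Its measure is at least $c/T$. Write such a line $\ell$ as $p+tv$, with $p$ its point nearest to $y$. Then
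\begin{equation}\label{eq:close}
\norm{(p+tv)-(y+tv_y)}<1/2\qquad(0\le t\le40T).
\end{equation}
The line meets $B(z,2T)$ at some $t\in[19T,21T]$, so it meets $B(z,9T)$ only in the range of \eqref{eq:close}. Hence it misses the disks $D_Q$ occurring in $h$, and $\int_\ell h\le-T/(16R^2)$.

The sets $\mathcal L_y$ are disjoint. Indeed, if $\ell\in\mathcal L_y\cap\mathcal L_{y'}$ and the projection of $y'$ to $\ell$ does not precede that of $y$, then by \eqref{eq:close} the segment from $y$ passes at distance less than $1$ from $y'$, so $y'=y$. Now \eqref{eq:radon} gives $NT/R^4\le CT^2/R^2$, as required.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section we assume Theorem \ref{thm:rec}, and pass to an invariant measure as in Furstenberg's correspondence principle.

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
For any $Y$, the set $V=Y\cap\vis_L(Y;\eps)$ is $\eps$-separated and satisfies $V\subseteq\vis_L(V;\eps)$. So we may assume that $\delta\le\eps$ and prove both parts for $\delta$-separated sets.

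Let $\Omega$ be the space of $\delta$-separated subsets of $\R^d$, including $\varnothing$, with the Chabauty--Fell topology of local convergence. It is compact and metrizable, and $\R^d$ acts on it by translations. Fix a continuous probability density $\chi$ supported in $B(0,1)$. For $y\in\omega\in\Omega$ put
\[
c_L(\omega,y)=1_{\vis_L(\omega;\eps)}(y)+\sigma\{u\mid y+\eps u\in\vis_L(\omega;\eps)\},\qquad
b_L(\omega)=\sum_{y\in\omega}\chi(y)c_L(\omega,y).
\]
The functions $b_L$ are uniformly bounded. By compactness of the set of directions and Fatou's lemma, they are upper semicontinuous and decrease to $b_\infty$ as $L\to\infty$.

We claim that $b_\infty(\omega)=0$ whenever $\omega$ satisfies the conclusions of Theorem \ref{thm:rec}. Let $y\in\omega$. For every $v$ we have $\omega\in\Lambda(\omega,-v)$, so there are $t_n\to\infty$ and $y_n\in\omega$ with $y_n-t_nv\to y$. Hence $y$ is $\eps$-hidden.

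Next choose a countable set $W$ of directions that realizes all the limit sets of $\omega$. Suppose that $p=y+\eps u\notin\omega$ is $\eps$-visible in direction $v$. The closed set
\[
K=\{\omega'\in\Omega\mid\omega'\cap B(p,\eps)=\varnothing\}
\]
contains $\omega-tv$ for all $t\ge0$. So it contains $\Lambda(\omega,-v)$, which equals $\Lambda(\omega,w)$ for some $w\in W$. The latter set contains $\omega$ and is invariant under $\R w$. Therefore the line $y+\R w$ misses $B(p,\eps)$, which forces $u\perp w$. Apart from the finitely many $u$ with $y+\eps u\in\omega$, the visible points of $\partial B(y,\eps)$ thus lie on countably many great subspheres. This proves the claim.

If the theorem fails, there are $Y_n\in\Omega$ and balls $B(x_n,T_n)$ with $T_n\ge n$ and
\[
\sum_{y\in Y_n\cap B(x_n,T_n)}c_n(Y_n,y)>\eta T_n^d .
\]
Let $\mu_n$ be the law of $Y_n-x$, with $x$ uniform in $B(x_n,T_n+1)$. Then $\int b_n\,d\mu_n\ge c$ for some $c=c(d,\eta)>0$. Any weak limit point $\mu$ of $(\mu_n)$ is invariant. Monotonicity and upper semicontinuity give $\int b_L\,d\mu\ge c$ for every finite $L$, and so $\int b_\infty\,d\mu\ge c$. This contradicts the claim.
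\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:dark}]
(1) A maximal $\eps$-separated subset $Y'\subseteq Y$ is $(R+\eps)$-dense. So, for large $L$, it has at least $cL^d$ points in each ball of radius $L$, where $c=c(d,\eps,R)>0$. By Theorem \ref{thm:main}, for large $L$ one of them has $c_L(Y',y)<\min\{\eta,1\}$. It remains to note that $\vis_L(Y;\eps)\subseteq\vis_L(Y';\eps)$.

(2) The centers form a $2$-separated set $Y$, with at least $c(d)T^d$ points by maximality. For large $T$, Theorem \ref{thm:main}(2) gives $y\in Y$ and a point $y+u\in\partial B(y,1)\setminus\vis_L(Y;1)$ that is not a point of contact with another ball. Every segment of length $L$ from $y+u$ meets an open ball of the packing. By compactness the same holds for $y+(1+s)u$ when $s>0$ is small, and this point is outside all the closed balls.
\end{proof}

\section{Proof of Theorem \ref{thm:rec}}\label{sec:rec}

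\subsection{Proof outline}
On the torus $\R^d/\Z^d$, a ray is dense in a translate of the smallest rational subspace containing its direction. We construct a substitute for the rational subspaces in an arbitrary system.

Choose a direction at each point, and follow it for a long random time. In \S\ref{subsec:max} we prove a maximal inequality, which shows that the position reached cannot concentrate on a set of small measure. In \S\ref{subsec:stab} we show that this absolute continuity leaves only countably many possibilities, at each point, for the subspace under which a limiting distribution is invariant. These subspaces play the role of the rational ones. A ray that follows one of them without lying in it drifts slowly away from it. In \S\ref{subsec:flag} we show that this drift produces invariance under a larger subspace. After at most $d$ steps we reach a subspace that contains the ray, including its initial point.

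\subsection{Terminology}
Let $\Gr$ be the compact space of all linear subspaces of $\R^d$, and let $\Pi_F$ be the orthogonal projection onto $F\in\Gr$. The non-empty closed subsets of $\Omega$ form a compact space under the Hausdorff metric. The maps $(\omega,v)\mapsto\Lambda(\omega,v)$ and $(\omega,F)\mapsto\overline{\omega+F}$ into this space are Borel, being iterated pointwise limits of continuous maps.

\begin{definition}
A \emph{height} is a Borel function $H\colon\Omega\times\Gr\to[0,\infty]$ such that the sets $\{F\mid H(\omega,F)\le m\}$ are finite for all $\omega$ and all $m<\infty$, and
\begin{equation}\label{eq:height}
H(\omega+x,F)\le H(\omega,F)+\dist(x,F)\qquad\text{for all }\omega,x,F.
\end{equation}
Put $\cF_H(\omega)=\{F\mid H(\omega,F)<\infty\}$. This set is countable, and depends only on the orbit of $\omega$. We call $H$ \emph{full} if every $\cF_H(\omega)$ contains $\{0\}$ and $\R^d$ and is closed under intersections. A height $H'$ \emph{extends} $H$ if $\cF_H(\omega)\subseteq\cF_{H'}(\omega)$ for all $\omega$.
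\end{definition}

By the Lusin--Novikov theorem \cite[18.10]{Ke}, if the sets $\cF_H(\omega)$ are non-empty then there are Borel maps $E_i\colon\Omega\to\Gr$ with
\begin{equation}\label{eq:enum}
\cF_H(\omega)=\{E_1(\omega),E_2(\omega),\dots\}.
\end{equation}
Any sequence of heights $H_1,H_2,\dots$ has a common full extension. To obtain one, take $H'=\inf_i(H_i+i)$, reset its values at $\{0\}$ and $\R^d$ to $0$, and then put
\[
H(\omega,F)=\inf\Big\{\max_iH'(\omega,F_i)\ \Big|\ F=F_1\cap\dots\cap F_d\Big\}.
\]

\subsection{A maximal inequality}\label{subsec:max}
In this subsection $c,C>0$ depend only on $d$. For $f\ge0$ on $\R^d$ and $T\ge2$ put
\[
\cM_Tf(x)\df\sup_{v\in\SS^{d-1}}\frac1{\log T}\int_1^Tf(x+tv)\,\frac{dt}t .
\]

\begin{prop}\label{prop:max}
Let $f\ge0$ be smooth and supported in $B(0,3T)$, and put $\bar f=f+\norm{\nabla f}+\norm{D^2f}$. Then
\[
\int_{B(0,T)}(\cM_Tf)^d\le C\int\bar f^{\,d}.
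\]
\end{prop}

The proof uses the quaternionic Monge--Amp\`ere equation. That method is not ours: the equation is a key ingredient of OpenAI's work on local smoothing \cite{OAI} (see also \cite{Wa}), and local smoothing implies the Nikodym maximal estimate with a loss of $T^{o(1)}$. We need logarithmic averages and no loss, so we give a direct proof which does not use the results of \cite{OAI}.

For a real quadratic form $M$ on $\HH^d=\R^{4d}$ let
\[
M^\sharp(q)=\tfrac14\big(M(q)+M(qi)+M(qj)+M(qk)\big).
\]
Then $M^\sharp(q)=q^*Aq$ for a hyperhermitian matrix $A$. Let $P(M)$ be the Moore determinant of $A$, the product of its $d$ real eigenvalues. It is a homogeneous polynomial of degree $d$ in $M$, and $P(M)^4$ is the real determinant of $M^\sharp$. Its polarization $P(M_1,\dots,M_d)$ is non-negative when all $M_i^\sharp\ge0$; see \cite[\S1]{A1}. A smooth function $u$ is \emph{plurisubharmonic} if $(D^2u)^\sharp\ge0$. Equivalently, $\tau\mapsto u(q+q'\tau)$ is subharmonic in $\tau\in\HH=\R^4$ for all $q,q'$.

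\begin{thm}[Alesker {\cite[Theorem 0.1.4]{A2}}]\label{thm:alesker}
If $B\subseteq\HH^d$ is a ball and $\Phi\in C^\infty(\overline B)$ is positive, there is a plurisubharmonic $u\in C^\infty(\overline B)$ with $P(D^2u)=\Phi$ and $u|_{\partial B}=0$.
\end{thm}

The next lemma is the quaternionic form of an inequality of B\l ocki \cite{Bl}.

\begin{lem}\label{lem:blocki}
Let $u,\varphi\in C^\infty(\overline B)$ be plurisubharmonic, with $u|_{\partial B}=0$ and $-K\le\varphi\le0$. Then
\[
\int_B(-u)^dP(D^2\varphi)\le d!\,K^d\int_BP(D^2u).
\]
\end{lem}

\begin{proof}
Identify vectors of $\R^{4d}$ with linear forms, and let $(e_i)$ be the standard basis. For a linear form $\xi$, the form $(\xi^2)^\sharp$ has rank at most $4$, so $P(M+s\xi^2)$ is affine in $s$. Hence $P(\xi^2,\xi^2,\dots)=0$, and differentiation in $\xi$ gives $P(e_i\xi,\xi^2,\dots)=0$. Every symmetric $3$-tensor is a linear combination of cubes $\xi^3$, so $\sum_jP(e_ie_j,D^2\partial_jg,\dots)=0$ for smooth $g$. It follows that, for plurisubharmonic $u_2,\dots,u_d$, the positive semidefinite matrix $a_{ij}=P(e_ie_j,D^2u_2,\dots,D^2u_d)$ has divergence-free rows. Thus
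\[
P(D^2g,D^2u_2,\dots,D^2u_d)=\dv(a\nabla g).
\]

Note that $u\le0$. Let $I_k$ be the integral of $(-u)^kP(D^2\varphi,\dots,D^2\varphi,D^2u,\dots,D^2u)$, with $k$ copies of $D^2\varphi$. For $k\ge1$ form $a$ from $k-1$ copies of $\varphi$ and $d-k$ copies of $u$. Two integrations by parts give
\[
I_k=k\int_B(-u)^{k-1}\langle a\nabla u,\nabla\varphi\rangle
\le k\int_B(-\varphi)\dv\big((-u)^{k-1}a\nabla u\big)\le kKI_{k-1}.
\]
The omitted boundary term is non-positive, because $\varphi\le0$ and $\nabla u$ is a non-negative multiple of the outer normal. Iterating proves the lemma.
\end{proof}

Write $\tau=(t,t',\zeta)\in\R\times\R\times\R^2=\HH$. Let $\lambda$ be the product of the measure $t^{-2}dt\,dt'$ on $\{1\le t\le T,\ 0\le t'\le t\}$ with the uniform probability measure on $\{\norm\zeta\le1/(2T)\}$. Its total mass is $\log T$, and $\norm\tau\le2t$ on its support.

\begin{lem}\label{lem:super}
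If $U\ge0$ is superharmonic on $B(0,10T)\subseteq\HH$, then $\int U\,d\lambda\le C\,U(0)\log T$.
\end{lem}

\begin{proof}
We first show that, for $\tau_0=(t_0,t_0',\zeta_0)\ne0$,
\begin{equation}\label{eq:potential}
\int\norm{\tau-\tau_0}^{-2}d\lambda(\tau)\le C\norm{\tau_0}^{-2}\log T .
\end{equation}
This is clear for the part where $\norm{\tau-\tau_0}\ge\norm{\tau_0}/2$. On the remaining part, $t\ge\norm{\tau_0}/4$ and $\norm{\tau-\tau_0}\le2T$. Integration in $(t,t')$ then gives at most $16\pi\norm{\tau_0}^{-2}\log(1+4T^2\norm{\zeta-\zeta_0}^{-2})$, and averaging in $\zeta$ proves \eqref{eq:potential}.

By the Riesz decomposition it suffices to treat non-negative harmonic functions and the Green functions $G(\cdot,\tau_0)$ of the ball. If $U$ is harmonic on $B(0,5T)$, use Harnack's inequality. If $U=G(\cdot,\tau_0)$ with $\norm{\tau_0}<5T$, use \eqref{eq:potential} with $G(\tau,\tau_0)\le\norm{\tau-\tau_0}^{-2}$ and $G(0,\tau_0)=\norm{\tau_0}^{-2}-(10T)^{-2}\ge\frac34\norm{\tau_0}^{-2}$.
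\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:max}]
Assume $f\ne0$. Write $q=x+yi+w_1j+w_2k\in\HH^d$, with $x,y\in\R^d$ and $w=(w_1,w_2)\in\R^{2d}$. Put $B=B(0,20T)\subseteq\HH^d$ and $\rho^2=T^{-2}+\norm w^2$. If $\Pi$ is the projection onto $(w_1j+w_2k)\HH$, then
\[
(D^2\log\rho^2)^\sharp(q')=\rho^{-2}\norm{q'}^2-\rho^{-4}\norm w^2\norm{\Pi q'}^2 .
\]
So $\log\rho^2$ is plurisubharmonic, and $P(D^2\log\rho^2)=T^{-2}\rho^{-2d-2}$. The integrals of this function of $w$ over $\R^{2d}$ and over $\{\norm w\le1/(2T)\}$ are finite positive constants independent of $T$.

Let $0\le\chi\le1$ be a smooth radial cutoff, equal to $1$ on $B(0,1/2)$ and supported in $B(0,3/4)$. Define
\[
g(q)=f(x)\,\chi\big(y/(4T)\big)\,\chi(w)\log\rho^2 .
\]
This function is supported in $B$. On its support $\rho<1$, and $D^2g$ differs from $f(x)\chi(y/(4T))\chi(w)D^2\log\rho^2$ by $O(\bar f(x)/\rho)$. Since $\norm{D^2\log\rho^2}\le C\rho^{-2}$, we get
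\[
|P(D^2g)|\le C\bar f(x)^d\big(T^{-2}\rho^{-2d-2}+\rho^{1-2d}\big).
\]
Integration over $\norm y\le3T$ and $\norm w\le1$ gives $\int|P(D^2g)|\le CT^d\int\bar f^{\,d}$. Choose a smooth $\Phi>|P(D^2g)|$ on $\overline B$ with $\int_B\Phi\le CT^d\int\bar f^{\,d}$, and take $u$ from Theorem \ref{thm:alesker}.

We have $u\le g$. Otherwise $u-g$ has an interior maximum. There $D^2g\ge D^2u$, so $P(D^2g)\ge P(D^2u)=\Phi$, which is false.

Suppose $\norm x,\norm y\le T$ and $\norm w\le1/(2T)$, and let $v\in\SS^{d-1}\subseteq\R^d$. The function $U(\tau)=-u(q+v\tau)$ is non-negative and superharmonic on $B(0,10T)$. For $\tau$ in the support of $\lambda$, both cutoffs equal $1$ at $q+v\tau$, and $\rho^2\le2T^{-2}\le T^{-1}$ there. So $u\le g$ gives $U(\tau)\ge f(x+tv)\log T$. Lemma \ref{lem:super} now yields $\int_1^Tf(x+tv)\,dt/t\le CU(0)$, and hence
\[
-u(q)\ge c\,\cM_Tf(x)\log T .
\]
Apply Lemma \ref{lem:blocki} with $\varphi=\log\rho^2-\max_{\overline B}\log\rho^2$ and $K=C\log T$. We obtain
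\[
c\,T^d(\log T)^d\int_{B(0,T)}(\cM_Tf)^d\le\int_B(-u)^dP(D^2\varphi)\le CT^d(\log T)^d\int\bar f^{\,d}.\qedhere
\]
\end{proof}

\subsection{The stabilizer of a measure}\label{subsec:stab}
Let $Z$ be a compact metric space, and let $\R^d$ act on $\Omega\times Z$ through the first coordinate. A Borel map on $\Omega\times Z$ is \emph{invariant} if it is constant on orbits. The \emph{flow} of an invariant map $X\colon\Omega\times Z\to\R^d$ consists of the maps $p\mapsto p+sX(p)$, $s\in\R$.

\begin{prop}\label{prop:stab}
Let $\nu$ be a finite Borel measure on $\Omega\times Z$ whose first marginal is absolutely continuous with respect to $\mu$. There are an invariant map $S\colon\Omega\times Z\to\Gr$ and a height $H$ such that:
\begin{enumerate}
\item the flow of an invariant map $X$ preserves $\nu$ if and only if $X(p)\in S(p)$ for $\nu$-almost every $p$;
\item $S(\omega,z)\in\cF_H(\omega)$ for $\nu$-almost every $(\omega,z)$.
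\end{enumerate}
\end{prop}

Related invariance phenomena occur for stationary processes of flats, studied by Davidson and Kallenberg (see \cite{Ka}). The idea of extracting invariance from slow drift, used here and in \S\ref{subsec:flag}, is familiar from Ratner's work \cite{Ra}.

\begin{proof}
\emph{Step 1: smoothing.}
Let $\phi$ be the probability density on $\R^d$ proportional to $e^{-\norm x}$, and let $\tilde\nu$ be the average of the translates of $\nu$ against $\phi$. The Fourier transform of $\phi$ has no zeros. By Wiener's Tauberian theorem, applied to the functions $x\mapsto\int h(p+x)\,d\nu(p)$ with $h$ continuous, the map $\nu\mapsto\tilde\nu$ is injective. Flows of invariant maps commute with translations, so such a flow preserves $\nu$ exactly when it preserves $\tilde\nu$. The two measures also agree on invariant sets. We may therefore replace $\nu$ by $\tilde\nu$.

Write $\nu=\int\delta_\omega\otimes\nu_\omega\,d\mu(\omega)$, with finite measures $\nu_\omega$ on $Z$. Then $\tilde\nu$ has the disintegration $\tilde\nu_\omega=\int\nu_{\omega-x}\phi(x)\,dx$. Reset $\tilde\nu_\omega$ to $0$ on the invariant null set where it is infinite. For all $\omega$ and $x$,
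\begin{equation}\label{eq:harnack}
\tilde\nu_{\omega+x}\le e^{\norm x}\tilde\nu_\omega .
\end{equation}
Take refining finite Borel partitions of $Z$ with diameters tending to $0$, and let $C_n(z)$ be the cell of $z$ in the $n$th one. For $p=(\omega,z)$ put
\[
\psi^n_p(x)=\log\frac{\tilde\nu_{\omega+x}(C_n(z))}{\tilde\nu_\omega(C_n(z))}.
\]
Where defined, these functions are $1$-Lipschitz in $x$. Let $G$ be the invariant set of $p$ for which they are all defined and converge pointwise, to $\psi_p$ say. The martingale convergence theorem, applied for rational $x$, shows that $G$ is conull in every fiber. It also shows that $d\tilde\nu_{\omega+x}/d\tilde\nu_\omega=e^{\psi_p(x)}$ for all $\omega$ and $x$. From now on we work in $G$. We have
\begin{equation}\label{eq:cocycle}
\psi_{p+y}(x)=\psi_p(x+y)-\psi_p(y).
\end{equation}
Thus $y\mapsto\psi_{p+y}$ is $2$-Lipschitz for the norm $\norm\cdot_\phi$ of $L^1(\phi\,dx)$. The same is true of $\psi^n$.

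For an invariant map $X$ and a continuous function $h$,
\begin{equation}\label{eq:RN}
\int h(p+X(p))\,e^{\psi_p(X(p))}\,d\tilde\nu(p)=\int h\,d\tilde\nu .
\end{equation}
For countably valued $X$ this follows from the invariance of $\mu$, on each level set of $X$ separately. The general case follows by uniform approximation. So $p\mapsto p+X(p)$ preserves $\tilde\nu$ if and only if $\psi_p(X(p))=0$ almost everywhere.

\emph{Step 2: the subspace $S$.}
Put
\[
\Delta(p,e)=\max_{0\le s\le1}\norm{\psi_{p+se}-\psi_p}_\phi,\qquad S(p)=\{e\in\R^d\mid\Delta(p,e)=0\},
\]
and $S=\{0\}$ outside $G$. By \eqref{eq:cocycle}, $S(p)$ is the largest subspace whose translations change $\psi_p$ only by constants. It is constant on orbits. It is Borel in $p$, since $\Delta$ is Borel in $p$ and continuous in $e$.

The restriction of $\psi_p$ to $S(p)$ is linear, and does not change along the orbit of $p$. Let $X(p)\in S(p)$ be its gradient. Then \eqref{eq:RN} with $h=1$ gives $\int e^{\norm X^2}d\tilde\nu=\int1\,d\tilde\nu$, so $X=0$ almost everywhere. Removing an invariant null set from $G$, we may assume that $\psi_p$ vanishes on $S(p)$. This proves the ``if'' part of (1).

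Conversely, suppose that the flow of $X$ preserves $\tilde\nu$. Translations preserve null sets, so for almost every $p$ we have $\psi_{p+x}(sX(p))=0$ for all rational $x$ and $s$. By \eqref{eq:cocycle}, $X(p)\in S(p)$.

\emph{Step 3: the height.}
Put
\[
a(\omega,F)=\tilde\nu_\omega\{z\mid(\omega,z)\in G,\ S(\omega,z)=F\}.
\]
Then $\sum_Fa(\omega,F)<\infty$. For $x\in F$ we have $a(\omega+x,F)=a(\omega,F)$, because $\psi_p$ vanishes on $S(p)$. Together with \eqref{eq:harnack}, this shows that $H=\max\{0,-\log a\}$ is a height. It remains to show that the set
\[
N=\{p=(\omega,z)\in G\mid a(\omega,S(p))=0\}
\]
is null.

\emph{Step 4: the set $N$ is null.}
Suppose not. The part of $N$ where $S=\R^d$ is null, by the definition of $a$. So there are $k<d$, $\gamma>0$ and a set $N'\subseteq N$ of positive measure on which $\dim S(p)=k$ and
\begin{equation}\label{eq:gamma}
\Delta(p,e)\ge\gamma\qquad\text{for all unit vectors }e\perp S(p).
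\end{equation}
The functions $r_n(p)=\sup_{\norm y\le1}\|\psi^n_{p+y}-\psi_{p+y}\|_\phi$ tend to $0$ boundedly on $G$. Let $r_n^*(p)$ be the supremum of the averages of $x\mapsto r_n(p+\Pi_{S(p)}x)$ over balls centered at $0$. By continuity along orbits, $r_n\le r_n^*$. By (1), the maps $p\mapsto p+\Pi_{S(p)}x$ form a measure preserving action of $\R^d$. Wiener's maximal ergodic inequality \cite{Wi} therefore gives $r_n^*\to0$ in measure.

Given $\alpha>0$, choose $n$ such that $N''=N'\cap\{r_n^*<\alpha\}$ has positive measure. For some $\omega$ and some cell of the $n$th partition, the set of $z$ in that cell with $(\omega,z)\in N''$ has positive $\tilde\nu_\omega$-measure. By the definition of $N$, the map $S$ is not constant on this set. So it provides two points $p,p'\in N''$ for which $F=S(p)$ and $F'=S(p')$ are different, while $\psi^n_{p+x}=\psi^n_{p'+x}$ for all $x$.

Let $\theta=\norm{\Pi_F-\Pi_{F'}}>0$, and for $\norm x\le1/\theta$ put
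\[
D(x)=\|\psi_{p+\Pi_{F'}x}-\psi_p\|_\phi .
\]
We have $\norm{\Pi_{F'}x-\Pi_Fx}\le1$, $\psi_{p'+\Pi_{F'}x}=\psi_{p'}$ and $\norm{\psi_{p'}-\psi_p}_\phi\le2\alpha$. Comparing with $\psi^n_{p+\Pi_{F'}x}=\psi^n_{p'+\Pi_{F'}x}$, we get
\[
D(x)\le r_n(p+\Pi_Fx)+r_n(p'+\Pi_{F'}x)+2\alpha .
\]
Hence the average of $D$ over $B(0,1/\theta)$ is at most $4\alpha$.

On the other hand, $D(x)=\norm{\psi_{p+Ax}-\psi_p}_\phi$, where $A=(I-\Pi_F)\Pi_{F'}$. Since $\dim F=\dim F'$, we have $\norm A=\theta$. So $D$ is $2\theta$-Lipschitz, and the image of the closed ball of radius $1/\theta$ under $A$ contains a segment from $0$ to a unit vector orthogonal to $F$. By \eqref{eq:gamma}, $\max D\ge\gamma$. The average of $D$ is therefore at least a positive constant depending only on $d$ and $\gamma$. For small $\alpha$ this is a contradiction.
\end{proof}

\subsection{The flag of a ray}\label{subsec:flag}
This subsection proves the following form of Theorem \ref{thm:rec}, in which the direction is chosen measurably.

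\begin{prop}\label{prop:random}
Let $\kappa_0$ be a Borel probability measure on $\Omega\times\SS^{d-1}$ with first marginal $\mu$. There is a height $H$ such that, for $\kappa_0$-almost every $(\xi,v)$,
\begin{equation}\label{eq:goal}
\Lambda(\xi,v)=\overline{\xi+F}\qquad\text{for some }F\in\cF_H(\xi).
\end{equation}
\end{prop}

Fix a smooth compactly supported probability density $\beta$ on $\R^d$, and let $\kappa$ be the average against $\beta$ of the translates of $\kappa_0$ in the first coordinate. Property \eqref{eq:goal} is Borel and invariant under translations of $\xi$, so it suffices to prove it $\kappa$-almost everywhere.

For $n\ge2$ consider the probability measure
\[
\PP_n=\kappa\otimes\frac{1_{[1,n]}(t)\,dt}{t\log n}\qquad\text{on }\ \Omega\times\SS^{d-1}\times(0,\infty).
\]
We take the ultraproduct of these spaces along a non-principal ultrafilter. In this subsection ``most $n$'' and $\lim$ refer to that ultrafilter, and sequences that agree for most $n$ are identified. A sample point is a sequence $(\xi_n,v_n,t_n)$. The Loeb measure \cite{Lo} is the complete probability measure $\PP$ for which
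\[
\PP\{(\xi_n,v_n,t_n)\in A_n\text{ for most }n\}=\lim\PP_n(A_n)
\]
for all Borel sets $A_n$. Events of this form are called \emph{internal}. They form an algebra, which generates the measurable sets up to null sets. The limit of a sequence of Borel random variables in a compact metric space is measurable, and its law is the weak limit of their laws. Put
\[
\omega_n=\xi_n+t_nv_n,\qquad(\xi,v,\omega)=\lim(\xi_n,v_n,\omega_n).
\]
Then $(\xi,v)$ has law $\kappa$, and $\lim t_n=\infty$ almost surely. The next lemma is the only use of the maximal inequality.

\begin{lem}\label{lem:transfer}
The law of $\omega$ is absolutely continuous with respect to $\mu$. For every Borel map $b$ from $\Omega$ to a compact metric space, $\lim b(\omega_n)=b(\omega)$ almost surely. Likewise $\lim b(\xi_n,v_n)=b(\xi,v)$ almost surely, for such maps on $\Omega\times\SS^{d-1}$.
\end{lem}

\begin{proof}
For a Borel set $A\subseteq\Omega$ and $\xi\in\Omega$ put $f_\xi(x)=\int1_A(\xi+x+x')\beta(x')\,dx'$. With constants depending only on $d$ and $\beta$, we have $\bar f_\xi\le C$ and $\int\bar f_\xi(x)\,d\mu(\xi)\le C\mu(A)$ for every $x$. Apply Proposition \ref{prop:max} with $T=n$ to $\chi(x/(4n))f_\xi(x)$, where $\chi$ is the cutoff from its proof, and integrate in $\xi$. Since $\cM_nf_\xi(x)=\cM_nf_{\xi+x}(0)$, this gives $\int\cM_nf_\xi(0)^d\,d\mu\le C\mu(A)$. Hence
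\begin{equation}\label{eq:ac}
\PP_n\{\xi+tv\in A\}\le\int\cM_nf_\xi(0)\,d\mu(\xi)\le C\mu(A)^{1/d}.
\end{equation}
The bound passes to the law of $\omega$ for open $A$, and then for all Borel $A$ by regularity.

By Lusin's theorem, $b$ is continuous on a compact set $K$ with $\mu(\Omega\setminus K)$ as small as we wish. If $\omega_n\in K$ for most $n$, then $\lim b(\omega_n)=b(\omega)$. By \eqref{eq:ac}, the probability of this event is as close to $1$ as we wish. The same argument applies to $(\xi_n,v_n)$, whose law is $\kappa$ for all $n$.
\end{proof}

Let $H$ be a full height. At a given sample point, a \emph{flat} (or \emph{$H$-flat}) is a sequence $\FF=(F_n)$ in $\Gr$ with $\lim H(\omega_n,F_n)<\infty$. Inclusions, intersections and dimensions of flats are understood for most $n$. We write
\[
F=\lim F_n,\qquad\theta_n(\FF)=\dist(v_n,F_n).
\]

\begin{lem}\label{lem:flats}
Almost surely, the flats are exactly the sequences $(E_i(\omega_n))_n$, $i\ge1$, with $E_i$ as in \eqref{eq:enum}. Each of the following also holds almost surely.
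\begin{enumerate}
\item The map $\FF\mapsto F$ is a bijection from the flats onto $\cF_H(\omega)$, and $\FF\subseteq\FF'$ if and only if $F\subseteq F'$.
\item For flats $\FF,\FF'$, the intersection $\FF\cap\FF'$ is a flat, and there is $M<\infty$ with $\theta_n(\FF\cap\FF')\le M(\theta_n(\FF)+\theta_n(\FF'))$ for most $n$.
\item For a given Borel map $b$ from $\Omega\times\Gr$ to a compact metric space, every flat satisfies $\lim b(\omega_n,F_n)=b(\omega,F)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:transfer}, with values in $[0,\infty]$, a finite non-negative Borel function of $\omega_n$ almost surely has a finite limit. Apply this to each $H(\cdot,E_i(\cdot))$. Apply it also, for each integer $m$, to the least $j$ such that $E_1,\dots,E_j$ include all subspaces of height at most $m$. This proves the first assertion.

For the rest, apply Lemma \ref{lem:transfer} to the following countably many maps: $E_i$; $b(\cdot,E_i(\cdot))$; the indicators of the relations $E_i\subseteq E_j$ and $E_i\cap E_j=E_k$; and the least $M\ge0$ such that $\dist(x,E_i\cap E_j)\le M(\dist(x,E_i)+\dist(x,E_j))$ for all $x$.
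\end{proof}

If $H'$ extends $H$, then (3) with $b=H'$ shows that almost surely every $H$-flat is an $H'$-flat.

Write $\FF'\preceq\FF$ if, for some $M<\infty$, we have $\theta_n(\FF')\le M\theta_n(\FF)$ for most $n$. This is a total preorder. Write $\FF'\prec\FF$ if $\FF\preceq\FF'$ fails.

\begin{definition}
A flat $\FF$ is \emph{extremal} if it is contained in every flat $\FF'\preceq\FF$. It is \emph{drifting} if $\lim t_n\theta_n(\FF)=\infty$. In that case its \emph{drift} is the unit vector $e=\lim e_n$, where
\[
e_n=(v_n-\Pi_{F_n}v_n)/\theta_n(\FF).
\]
The \emph{flag} is the following sequence of flats. Put $\FF^0=\{0\}$. If $\FF^j$ is drifting, let $\FF^{j+1}$ be the smallest flat $\prec\FF^j$. Otherwise put $\FF^{j+1}=\FF^j$.
\end{definition}

The smallest flat exists almost surely: the flats $\prec\FF^j$ include $\R^d$, and are closed under intersections by Lemma \ref{lem:flats}(2). The enumeration in that lemma shows that the flag is measurable.

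Each member of the flag is extremal by construction. So $\FF^j\subsetneq\FF^{j+1}$ when $\FF^j$ is drifting, and $\FF^d$ is not drifting. Conversely, every extremal drifting flat $\FF$ is a member. Indeed, take the largest $j\le d$ with $\FF\preceq\FF^j$. Then $\FF^j$ is drifting, so $j<d$. If $\FF\prec\FF^j$, then $\FF\supseteq\FF^{j+1}$, so $\FF\preceq\FF^{j+1}$, contrary to the choice of $j$. Hence $\FF^j\preceq\FF$, and the two extremal flats coincide.

\begin{lem}\label{lem:saturate}
There is a full height $H$ whose flag is almost surely equal to the flag of any given full extension of $H$.
\end{lem}

\begin{proof}
Suppose $H$ has this property for $\FF^0,\dots,\FF^j$, as every full height does for $j=0$. Passing to further full extensions can then only shrink $\FF^{j+1}$. Replace $H$ by a full extension that minimizes the expectation of $\dim\FF^{j+1}$. One exists, because a minimizing sequence has a common full extension. The new height has the property for $\FF^0,\dots,\FF^{j+1}$. After $d$ steps we are done.
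\end{proof}

Fix this height $H$. Let $D_k$ be the event that there is an extremal drifting flat of dimension $k$. Such a flat is unique, since any two extremal flats are nested. We now move along the ray for the time it takes to drift a fixed distance from this flat.

\begin{lem}\label{lem:shift}
Let $s\in\R$, and on $D_k$ let $\FF$ be the extremal drifting flat of dimension $k$. The map
\[
\Theta_s\colon(\xi_n,v_n,t_n)\longmapsto\big(\xi_n,v_n,t_n+s/\theta_n(\FF)\big)
\]
is a measure preserving bijection of $D_k$. Almost surely it leaves $\FF$, the later members of the flag, and their drifts unchanged.
\end{lem}

\begin{proof}
The ratio of the new time to the old one has limit $1$. By \eqref{eq:height}, the flats $\preceq\FF$ are the same at a sample point and at its image. So $\FF$ is extremal and drifting at the image, and $\Theta_s$ is a bijection of $D_k$ with inverse $\Theta_{-s}$. The later members of the flag, and whether they are drifting, are determined by the flats $\preceq\FF$. It remains to prove that the measure is preserved.

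Write $\theta(F)=\dist(v,F)$. For integers $m\ge1$ and $M\ge m+2|s|$, let $D(m,M)$ be the Borel set of triples $(\xi,v,t)$ for which some $F$ of dimension $k$ satisfies:
\begin{itemize}
\item $H(\xi+tv,F)\le m$ and $t\,\theta(F)\ge M$;
\item $F\subseteq F'$ whenever $H(\xi+tv,F')\le M$ and $\theta(F')\le M\theta(F)$.
\end{itemize}
Such an $F$ is unique. A sample point lies in $D_k$ exactly when there is an $m$ such that, for every $M$, most of its terms lie in $D(m,M)$.

For fixed $(\xi,v)$, the map $t\mapsto t+s/\theta(F)$ is injective on $D(m,M)$. Indeed, suppose that $t_1+s/\theta(F_1)=t_2+s/\theta(F_2)$ with $\theta(F_2)\le\theta(F_1)$. Then $|t_1-t_2|\le|s|/\theta(F_2)$, so $H(\xi+t_1v,F_2)\le m+|s|\le M$ by \eqref{eq:height}. Hence $F_1\subseteq F_2$, which gives $F_1=F_2$ and $t_1=t_2$.

As $\cF_H(\xi)$ is countable, this injection is a translation on each of countably many pieces, and so it preserves Lebesgue measure. It changes $t$ by a factor within $|s|/M\le1/2$ of $1$. Therefore, for a Borel set $A_n$ of triples, the preimage of $A_n$ in $D(m,M)$ has $\PP_n$-measure at most
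\[
(1+|s|/M)\,\PP_n(A_n)+O(1/\log n).
\]
Take the limit in $n$, then let $M\to\infty$, and then $m\to\infty$. We find that $\Theta_s^{-1}A$ is measurable and $\PP(\Theta_s^{-1}A)\le\PP(A)$ for every internal event $A$, and hence for every measurable $A$. The same inequality for $-s$ gives equality when $A\subseteq D_k$.
\end{proof}

We record the flag by labels $z_0,\dots,z_d$. If the flag has a member $\FF$ of dimension $k$, let $z_k=(F,e)$, where $e$ is its drift, or $e=0$ if it is not drifting. Otherwise let $z_k=*$, an extra isolated symbol. Put
\[
Z_k=(\xi,v,z_k,\dots,z_d),
\]
and let $\nu_k$ be the law of $(\omega,Z_k)$ restricted to the event $z_k\ne*$.

\begin{lem}\label{lem:invariant}
For every $k$ and every $x\in\R^d$, the measure $\nu_k$ is preserved by $(\omega,Z_k)\mapsto(\omega+\Pi_Fx,Z_k)$, where $z_k=(F,e)$.
\end{lem}

\begin{proof}
The case $k=0$ is trivial. Assume the assertion for some $k$, and let $\nu$ be the restriction of $\nu_k$ to $\{e\ne0\}$, which is the law of $(\omega,Z_k)$ on $D_k$. Let $\FF'$ be the member of the flag that follows $\FF$; its limit $F'$ is a function of $Z_k$. We show that translation by $\Pi_{F'}x$ preserves $\nu$. The lemma then follows by strong induction. Indeed, for $l\ge1$, the measure $\nu_l$ is obtained by restricting these measures to $\{\dim F'=l\}$, forgetting the labels below $z_l$, and summing over $k<l$.

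We first show that the flow of $e$ preserves $\nu$. For $h\in C(\Omega)$ put
\[
h^*(\omega,F)=\limsup_{r\to\infty}\frac1{|B(0,r)|}\int_{B(0,r)}h(\omega+\Pi_Fx)\,dx .
\]
This Borel function does not change when $\omega$ is translated by a vector of $F$. The functions $x\mapsto h^*(\omega+x,F)$ have a common modulus of continuity. Let $b$ be a bounded Borel function of $Z_k$. By the inductive hypothesis and the pointwise ergodic theorem \cite{Wi},
\begin{equation}\label{eq:average}
\int h(\omega+se)\,b\,d\nu=\int h^*(\omega+se,F)\,b\,d\nu\qquad(s\in\R).
\end{equation}
The map $\Theta_s$ replaces $\omega_n$ by $\omega_n+sv_n/\theta_n(\FF)$, which lies in $\omega_n+se_n+F_n$. Hence, almost surely on $D_k$,
\[
h^*(\omega,F)\circ\Theta_s=\lim h^*(\omega_n+se_n,F_n)=h^*(\omega+se,F).
\]
The first equality is Lemma \ref{lem:flats}(3) at the image point, which applies by Lemma \ref{lem:shift}. The second is Lemma \ref{lem:flats}(3) for the translates of $h^*$ by rational vectors, together with the common modulus of continuity. Since $\Theta_s$ preserves both $\PP|_{D_k}$ and $Z_k$, the right side of \eqref{eq:average} is independent of $s$. So the flow of $e$ preserves $\nu$.

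By Lemma \ref{lem:transfer}, Proposition \ref{prop:stab} applies to $\nu$. Let $S=S(\omega,Z_k)$ be the subspace that it provides, and let $H'$ be a common full extension of $H$ and of the height that it provides. Almost surely on $D_k$ we have $F\subseteq S$, $e\in S$ and $S\in\cF_{H'}(\omega)$. By Lemma \ref{lem:flats}(1), $S$ is the limit of an $H'$-flat $\mathbf S=(S_n)$ containing $\FF$. Then
\[
\theta_n(\mathbf S)=\theta_n(\FF)\,\dist(e_n,S_n),\qquad\lim\dist(e_n,S_n)=\dist(e,S)=0 .
\]
So $\mathbf S\prec\FF$. The flags of $H$ and $H'$ agree by Lemma \ref{lem:saturate}, and therefore $\FF'\subseteq\mathbf S$. Thus $F'\subseteq S$, and Proposition \ref{prop:stab}(1) gives the required invariance.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:random}]
Let $\FF=\FF^d$. All assertions below hold almost surely. Since $\FF$ is not drifting, \eqref{eq:height} gives
\[
\lim H(\xi_n,F_n)\le\lim H(\omega_n,F_n)+\lim t_n\theta_n(\FF)<\infty .
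\]
The proof of Lemma \ref{lem:flats}, with $\xi_n$ in place of $\omega_n$, shows that there is an $i$ with $F_n=E_i(\xi_n)$ for most $n$. So $F=E_i(\xi)\in\cF_H(\xi)$.

As $\lim t_n=\infty$, we have $\lim\theta_n(\FF)=0$, that is, $v\in F$. Lemma \ref{lem:transfer}, applied to the indicators of the relations $v\in E_i(\xi)$, shows that $v_n\in F_n$ for most $n$. Hence $\overline{\xi_n+F_n}=\overline{\omega_n+F_n}$ for most $n$. By Lemmas \ref{lem:transfer} and \ref{lem:flats}(3) we may pass to the limit, and we get
\begin{equation}\label{eq:closures}
\overline{\xi+F}=\overline{\omega+F}.
\end{equation}

For each fixed pair $(\xi,v)$, the distance from $\xi+tv$ to $\Lambda(\xi,v)$ tends to $0$ as $t\to\infty$. Its $\PP_n$-expectation therefore tends to $0$, and Lemma \ref{lem:transfer} gives $\omega\in\Lambda(\xi,v)$. The labels $Z_k$ include $(\xi,v)$. So Lemma \ref{lem:invariant}, restricted to $\{e=0\}$, gives $\omega+\Pi_Fx\in\Lambda(\xi,v)$ for all rational $x$. By \eqref{eq:closures}, $\overline{\xi+F}\subseteq\Lambda(\xi,v)$. The opposite inclusion holds because $v\in F$. This proves \eqref{eq:goal}.
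\end{proof}

\subsection{Proof of Theorem \ref{thm:rec}}
Call a probability measure $\pi$ on $\SS^{d-1}$ \emph{bad for $\omega$} if
\[
\pi\{v\mid\omega\in\Lambda(\omega,v)\}=0\qquad\text{or}\qquad(\pi\otimes\pi)\{(v,v')\mid\Lambda(\omega,v)=\Lambda(\omega,v')\}=0 .
\]
This is a Borel condition on the pair $(\omega,\pi)$. If $\omega$ violates (1), some Dirac mass is bad for it. If $\omega$ violates (2), the range of $v\mapsto\Lambda(\omega,v)$ is an uncountable analytic set. It contains a Cantor set, and so carries a non-atomic probability measure. Lifting this measure by a measurable section gives a measure that is bad for $\omega$.

By the Jankov--von Neumann theorem \cite[18.1]{Ke}, there is a $\mu$-measurable family of probability measures $\pi_\omega$ such that $\pi_\omega$ is bad for $\omega$ whenever some measure is. Apply Proposition \ref{prop:random} to $\kappa_0=\int\delta_\omega\otimes\pi_\omega\,d\mu(\omega)$. For almost every $\omega$ and $\pi_\omega$-almost every $v$, the set $\Lambda(\omega,v)$ is one of the countably many sets $\overline{\omega+F}$, $F\in\cF_H(\omega)$, and each of these contains $\omega$. So, for almost every $\omega$, the measure $\pi_\omega$ is not bad. No measure is bad for such an $\omega$, and hence it satisfies (1) and (2).\qed

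\section{Some Open Problems}\label{sec:open}

\subsection{A power saving}
For complete lines, the following question is the higher dimensional minimal distance problem of \cite{MWZ,HPVZ}.

\begin{question}
Is there, for every $d$, a number $\gamma_d>0$ such that $\#(Y\cap B(0,T)\cap\vis(Y;1))=O(T^{d-\gamma_d})$, uniformly in $Y\subseteq\R^d$?
\end{question}

\subsection{The size of a dark forest}
By Theorem \ref{thm:plane}, an $R$-dense planar set has an $\eps$-hidden center in every disk of radius $CR^4/\eps^3$, for $\eps\le R$.

\begin{question}
For fixed $d$ and $\eta$, can the ratio $L/\eps$ in Corollary \ref{cor:dark}(1) be bounded by a polynomial in $R/\eps$?
\end{question}

\end{document}
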